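\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Ent}{{\sf Ent}}
\newcommand{\supp}{{\rm supp}}

\begin{document}

\begin{center}
{\Large\bf Order Types of Independent Points\\[2pt] Concentrate in Every Dimension}
\end{center}

\begin{center}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We study the order type of $n$ independent points drawn from a probability
measure on $\R^d$. We show that, for every $d\ge2$ and every measure that
charges no hyperplane, the order type lies with probability tending to one in a
vanishing fraction of all simple order types. This holds for labelled and for
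unlabelled order types, with no regularity assumption. Goaoc and Welzl
conjectured the case $d=2$. The proof has two parts. First, a rigidity theorem
shows that changing the hyperplane at infinity separates every measure from the
uniform law on order types, with the possible exception of the multivariate
Cauchy laws. Then we treat the Cauchy laws by adding to the sample $d+1$ points
that are almost coplanar.
\end{abstract}

\section{Introduction}

Given points $x_1,\ldots,x_n\in\R^d$ in general position, their
\emph{order type} is the list of orientations of the simplices that they span.
It determines the convex hull, the set of triangulations, and the course of any
algorithm that uses only orientation tests. The usual way to generate a random
order type is to draw the points independently from a fixed measure $\mu$. We
want to know how much of the space of order types this reaches.

Let $\mathcal O_n$ be the set of order types of $n$ points in general position,
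either labelled or unlabelled. Following \citet{GW23}, we say that $\mu$
\emph{exhibits concentration} if there are sets $A_n\subseteq\mathcal O_n$ with
\begin{equation}\label{eq:conc}
\Pp\bigl[\text{the order type of the sample is in }A_n\bigr]\to1
\qquad\text{and}\qquad \frac{|A_n|}{|\mathcal O_n|}\to0 .
\end{equation}
Equivalently, the total variation distance between the sampled order type and a
uniform one tends to one. Goaoc and Welzl proved (\ref{eq:conc}) in the plane
for Gaussian measures and for the uniform measure on a convex polygon or a
smooth convex body. They conjectured it for every planar measure that charges no
line (Conjectures 1.7 and 1.8 in the arXiv version of their paper). We prove it
in all dimensions.

\begin{theorem}\label{thm:main}
Let $d\ge2$, and let $\mu$ be a probability measure on $\R^d$ that gives zero
mass to every hyperplane. Then $\mu$ exhibits concentration, both for labelled
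and for unlabelled order types.
\end{theorem}

The condition on $\mu$ only says that the sample is in general position. The
condition on $d$ is needed, since on the line the labelled order type of a
sample is an exactly uniform permutation.

The proof rests on a dichotomy. The uniform law on order types is essentially
unchanged when a hyperplane spanned by $d$ of the points is sent to infinity. A
measure that does not exhibit concentration must share this symmetry with
positive probability. We show that such a measure is a \emph{Cauchy law}, that
is, an affine image of the law with density proportional to
$(1+|x|^2)^{-(d+1)/2}$. Since $\mu$ may be singular and totally disconnected,
the difficulty is to recover a projective structure from the order types alone.

The Cauchy laws need a different argument. Their convex hulls have a bounded
expected number of facets, and their order types have the largest possible
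entropy up to $O(n)$. We augment the sample with $d+1$ almost coplanar points.
By exchangeability, this hardly changes the law of the probability of the
observed order type. But the orientation of the new points is nearly a fair
coin, which tends to halve that probability. The two facts are compatible only
if its logarithm is spread out.

{\em Prior Work On Random Order Types.}
The number of labelled order types is $n^{d^2n}e^{O(n)}$; see \citet{GP86} and
\citet{Alon86}. \citet{GHJSV18} show that, under any planar measure, two order
types of size six have probabilities that differ by a factor of more than $1.8$.
They also prove that the order type laws determine a compactly supported planar
measure up to projective maps, among measures whose support has nonempty
interior. \citet{DDGG18} conjectured (\ref{eq:conc}) for the square, and
\citet{CFH20} study the precision needed to realize sampled order types in
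$\R^d$. The closest work is \citet{GW23}, from which we take the grouping of
order types into projective classes. They show that a uniform labelled order
type has $2d+o(1)$ extreme points on average, and they obtain the unlabelled
version for $d=2$. This gives concentration when the number of extreme points of
the sample tends to infinity in probability. It does not apply when that number
stays bounded, nor to unlabelled order types with $d\ge3$.

{\em Outline.}
Section \ref{sec:charts} introduces changes of chart and a criterion for
concentration. Section \ref{sec:rigidity} states the rigidity theorem. Section
\ref{sec:cauchy} treats the Cauchy laws and completes the proof of Theorem
\ref{thm:main}. Section \ref{sec:final} lists what remains open. The longer
proofs are in the Appendix.

\section{Order Types and Charts}\label{sec:charts}

\subsection{Labelled and Unlabelled Order Types}

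Throughout, $c$ and $C$ are positive constants that depend only on $d$. Let
$\Sp$ be the unit sphere of $\R^{d+1}$ and $e$ its north pole. We identify
$\R^d$ with the open hemisphere $\Sp_+=\{x:e\cdot x>0\}$ by central projection.
The labelled order type of points $x_1,\ldots,x_n$ in an open hemisphere is
$$
\chi(i_0,\ldots,i_d)={\rm sign}\det(x_{i_0},\ldots,x_{i_d}).
$$
Let $X_1,X_2,\ldots$ be iid from $\mu$. Let $\chi_n$ be the labelled order type
of the first $n$ of them, and let $P_n$ be its law.

To treat both versions of Theorem \ref{thm:main} together, let $Q_n$ be the law
on labelled order types with $Q_n(\chi)\propto a(\chi)$. In the labelled case
$a=1$. In the unlabelled case $a(\chi)$ is the number of permutations that
preserve $\chi$, so that $Q_n$ is the law of a uniform unlabelled order type
with random labels. We need sets $A_n$, invariant under relabelling, with
$P_n(A_n)\to1$ and $Q_n(A_n)\to0$.

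Let $f(\chi)$ be the number of facets of the convex hull. Then
\begin{equation}\label{eq:aut}
1\le a(\chi)\le d!\,f(\chi).
\end{equation}
Indeed, if $i_1,\ldots,i_d$ span a facet, the relation
$\chi(i_1,\ldots,i_{d-1},j,l)>0$ linearly orders the indices other than
$i_1,\ldots,i_{d-1}$. So a symmetry is determined by its values at
$i_1,\ldots,i_d$, and these values span a facet.

\subsection{Changing the Chart}

The great spheres $x_i^\perp$ cut $\Sp$ into
$2\sum_{i\le d}\binom{n-1}{i}\ge2\binom nd$ open cells. Let $T(\chi)$ be the set
of sign vectors $({\rm sign}\,u\cdot x_i)_{i\le n}$ of these cells. The
arrangement has $2\binom nd$ vertices, namely the unit normals to $d$ of the
points, and each is incident to $2^d$ cells. The signs around a vertex can be
read from $\chi$, so $T(\chi)$ depends only on $\chi$.

For $s\in T(\chi)$, let $\chi^s$ be the order type of $s_1x_1,\ldots,s_nx_n$.
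The cell of $s$ has $f(\chi^s)$ vertices. The sets $\{\chi^s:s\in T(\chi)\}$
partition the labelled order types into \emph{classes}. For $n\ge d+2$ the map
$s\mapsto\chi^s$ is one-to-one if $d$ is even and two-to-one if $d$ is odd.

Let $\lambda$ be the law of $\pm X_1$ with a fair sign. It is symmetric and
gives zero mass to every great sphere. For $u\in\Sp$, let $P_n^u$ be the law of
the order type of $n$ iid points from $\lambda$ conditioned on $u\cdot x>0$.
Thus $P_n^e=P_n$. Let $\nu$ be the law of a unit normal to $X_1,\ldots,X_d$,
with a fair sign, and put
$$
U=\{u\in\Sp:\ P_n^u=P_n\ \text{for all }n\}.
$$

\begin{proposition}\label{pro:criterion}
If $\nu(U)=0$, then $\mu$ exhibits concentration.
\end{proposition}

\begin{proof}
Fix $\ell$. Let $t_\ell(\chi)$ be the law of the restriction of $\chi$ to a
random ordered $\ell$-tuple. Call $\chi$ \emph{typical} if
${\sf TV}(t_\ell(\chi),P_\ell)\le1/\ell$. By the law of large numbers for
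U-statistics, $\chi_n$ is typical with probability tending to one. Define
$$
J(\chi)=\sum_{s\in T(\chi)}f(\chi^s)\,\ind(\chi^s\text{ is typical}).
$$
This is constant on each class. It counts the incidences between vertices and
typical cells.

Condition on $X_1,\ldots,X_d$, and let $u$ be one of their normals. For each of
the $2^d$ cells $s$ at $u$, we have $t_\ell(\chi_n^s)\to P_\ell^u$ in
probability. By exchangeability,
$$
\limsup_n\frac{\E J(\chi_n)}{\binom nd}\le2^{d+1}\epsilon_\ell,
\qquad
\epsilon_\ell=\nu\{u:{\sf TV}(P^u_\ell,P_\ell)\le1/\ell\}.
$$
The sets in the definition of $\epsilon_\ell$ decrease to $U$, so
$\epsilon_\ell\to0$.

For $\gamma>0$, let $A_n$ consist of the typical $\chi$ with
$J(\chi)\le\gamma\binom nd$. Markov's inequality gives
$\liminf P_n(A_n)\ge1-2^{d+1}\epsilon_\ell/\gamma$. By (\ref{eq:aut}), in a
class that meets $A_n$ the set $A_n$ has conditional $Q_n$-probability at most
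$d!\,J/|T|\le d!\,\gamma/2$. So $Q_n(A_n)\le d!\,\gamma/2$. Take $\gamma$ small,
then $\ell$ large, and diagonalize.
\end{proof}

\section{Rigidity}\label{sec:rigidity}

\subsection{Notation}

We measure the distance between two charts by
$$
\rho(u,v)=\lambda\{x:(u\cdot x)(v\cdot x)<0\}.
$$
This is a continuous pseudometric on $\Sp$. It satisfies $\rho(u,-u)=1$ and is
additive along every great circle arc of length at most $\pi$. Hence each
\emph{fiber} $\{v:\rho(u,v)=0\}$ is closed, is spherically convex and contains
no antipodal pair. In particular it is contractible. We call $u$ \emph{sharp} if
its fiber is $\{u\}$. Let $B(u,r)$ be the open $\rho$-ball, and put
$$
\psi(u,r)=\lambda\{x:\ x^\perp\text{ meets }B(u,r)\}.
$$

\subsection{The Rigidity Theorem}

The next lemma holds for every symmetric probability measure $\lambda$ that
vanishes on great spheres. Part (b) is a continuous, one-sided form of a lemma
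of \citet{Welzl92}. Part (c) combines the zone theorem with the sampling method
of \citet{CS89}.

\begin{lemma}\label{lem:balls}
Let $0<r\le1/2$.
\begin{enumerate}
\item[(a)] $\nu$-almost every point is sharp.
\item[(b)] If $x,w\in\Sp$ and $w\cdot x\ge0$, then
$\nu\{u\in B(w,r):u\cdot x>0\}\ge cr^d$.
\item[(c)] $\int\psi(u,r)\,\nu(du)\le Cr$.
\end{enumerate}
\end{lemma}

\begin{theorem}[Rigidity]\label{thm:rigid}
If $\nu(U)>0$, then $\mu$ is a Cauchy law.
\end{theorem}

The proofs are in Sections \ref{app:balls} and \ref{app:rigid}. In outline,
every point of $U$ yields an isometry of $\rho$. Lemma \ref{lem:balls} shows
that an orbit of positive measure is the whole space. A cohomological argument
then shows that $\lambda$ has full support, and this forces the isometries to be
projective maps.

\textbf{Remark.}
The uniform measure on $\Sp_+$ is the standard Cauchy law. The other Cauchy laws
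are exactly the measures for which $\lambda$ is a linear image of the uniform
measure on $\Sp$. They all have the same $P_n$, and $U=\Sp$ for them. So the
converse of Theorem \ref{thm:rigid} also holds.

\section{The Cauchy Laws}\label{sec:cauchy}

\subsection{Notation}

In this section $\mu$ is uniform on $\Sp_+$. Put
$$
Z_n=-\log P_n(\chi_n),\qquad \Delta_n=Z_{n+1}-Z_n-d^2\log n .
$$
For $x\in\Sp_+$, let $\sigma_n(x)$ list the signs of
$\det(X_{i_1},\ldots,X_{i_d},x)$ over $i_1<\cdots<i_d\le n$. The \emph{cell} of
$x$ has measure $V_n(x)=\mu\{x':\sigma_n(x')=\sigma_n(x)\}$.

We will add $k=d+1$ points to the sample. Write $m=n+k$ and
$$
\theta=\bigl(\chi_n,\sigma_n(X_{n+1}),\ldots,\sigma_n(X_m)\bigr),
\qquad \Gamma_n=-\log\Pp(\chi_m\mid\theta)\ge0 .
$$
Thus $\theta$ records the orientations that involve at most one new point.

\subsection{Adding Independent Points}

The order type does not determine the positions of the points. Even so, the
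probability of the next extension has the same order as the measure of a cell.

\begin{lemma}\label{lem:increments}
For all $n\ge 2$ and all $x\in\Sp_+$,
$$
\text{(a) }\ \E V_n(x)\le Cn^{-d^2},\qquad
\text{(b) }\ \E|\Delta_n|\le C,\qquad
\text{(c) }\ \E\Gamma_n\le\frac{C\log n}{n}.
$$
\end{lemma}

\subsection{Adding Almost Coplanar Points}

For $0<s\le1/2$, the band $\{x\in\Sp_+:|u\cdot x|\le s\}$ has a measure
$\beta_s\asymp s$ that does not depend on $u$. Choose $u$ uniformly on $\Sp$,
and then choose $k$ points independently and uniformly in its band. Call their
joint law $\xi_s$. Under $\Pp_s$, the points $X_1,\ldots,X_n$ are iid from $\mu$
and $(X_{n+1},\ldots,X_m)$ is an independent draw from $\xi_s$. We keep $\Pp$
for the iid law. The functions $Z_m$, $\Delta_n$ and $\Gamma_n$ are always
computed from the iid law.

An iid sample already contains of order $\delta n$ tuples that are coplanar to
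within $\delta n^{-d}$. So one more is hidden once the labels are forgotten.

\begin{lemma}\label{lem:hidden}
Fix $\delta\in(0,1)$. The following hold uniformly in $s\in[\delta n^{-d},1/2]$
and in the event $A$.
\begin{enumerate}
\item[(a)] If $A$ is invariant under all permutations of $X_1,\ldots,X_m$, then
$\Pp_s(A)-\Pp(A)\to0$.
\item[(b)] Let $n<i\le n+j\le m$. Suppose that $A$ depends only on
$X_1,\ldots,X_{n+j}$ and is invariant under the permutations of these points
that fix $X_i$. Then $\Pp_s(A)\le C\sqrt{\Pp(A)/\delta}$ for $n\ge n_0(\delta)$.
\end{enumerate}
\end{lemma}

The next lemma says that a mixture of bounded product functions cannot tell a
thin band from a much thinner one. Its analogue for $d=1$ is false.

\begin{lemma}\label{lem:funk}
Given $M,L,\delta>0$, there is $s_0\in(0,1/2]$ with the following property. Let
$$
F(x_1,\ldots,x_k)=\int\prod_{j=1}^k b_y(x_j)\,\pi(dy),
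$$
where $\pi$ is a probability measure and $0\le b_y\le M$. Let
$\phi:[0,M^k]\to[0,1]$ be $L$-Lipschitz. Then
$\bigl|\int\phi(F)\,d\xi_s-\int\phi(F)\,d\xi_{s_0}\bigr|\le\delta$ for all
$s\le s_0$.
\end{lemma}

\subsection{Anticoncentration}

\begin{theorem}\label{thm:anti}
Under a Cauchy law, for every $L>0$,
$$
\sup_{z\in\R}\Pp\bigl(|Z_n-z|\le L\bigr)\to0 .
$$
\end{theorem}

The proofs of Lemmas \ref{lem:increments}--\ref{lem:funk} and of Theorem
\ref{thm:anti} are in Sections \ref{app:increments}--\ref{app:anti}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{pro:criterion} and Theorem \ref{thm:rigid}, we may assume
that $\mu$ is uniform on $\Sp_+$. A normal $u$ to $X_1,\ldots,X_d$ is a vertex
of the cell containing $e$ exactly when no other $X_j^\perp$ separates $u$ from
$e$. Here $\nu$ is uniform, so
$$
\E f(\chi_n)=2\binom nd\int\bigl(1-\angle(u,e)/\pi\bigr)^{n-d}\,\nu(du)\le C .
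$$
By (\ref{eq:aut}), $\log a(\chi_n)$ is bounded in probability. The log
likelihood ratio $\ell_n=\log(P_n/Q_n)$ equals $-Z_n-\log a$ plus a constant
that depends on $n$. Hence Theorem \ref{thm:anti} gives
$P_n(|\ell_n|\le L)\to0$ for every $L$. Also $P_n(\ell_n<-L)\le e^{-L}$ and
$Q_n(\ell_n>L)\le e^{-L}$. So $A_n=\{\ell_n>L_n\}$ satisfies (\ref{eq:conc})
when $L_n\to\infty$ slowly enough.
\end{proof}

\section{Final Remarks}\label{sec:final}

In any dimension $d\ge2$, independent sampling from a fixed measure reaches only
a vanishing fraction of the order types. Our proof gives no rate in
(\ref{eq:conc}), and it does not cover measures that change with $n$.

The proof also does not say whether a large uniform order type resembles a
Cauchy sample when only subconfigurations of bounded size are examined. It shows
that no other measure can play this role. Finding an efficient sampler with
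controlled bias, as asked by \citet{GW23}, remains open.

\section{Appendix}

\subsection{Technical Tools}\label{app:tools}

We use the following known results.

\begin{enumerate}
\item[(T1)] There are at most $(Cn^{d^2})^n$ labelled order types of $n$ points
in general position. This is Warren's bound on sign patterns, applied to
$\binom n{d+1}$ polynomials of degree $d$ in $dn$ variables \citep{Alon86}.

\item[(T2)] \emph{Zone theorem} \citep{ESS93}. In an arrangement of $n$ great
spheres of $\Sp$ in general position, the cells that meet one further great
sphere have at most $Cn^{d-1}$ vertices in total.

\item[(T3)] \citep[Section 6.3]{MZ55}. A compact metrizable group that acts
continuously, effectively and transitively on a connected, locally connected,
finite-dimensional compact metric space is a Lie group.

\item[(T4)] \emph{Vietoris--Begle theorem} \citep[Section 6.9]{Spanier66}. Let
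$\check H^*$ be \v Cech cohomology with coefficients in $\mathbb Z/2$. A
continuous surjection between compact metric spaces whose fibers are acyclic
induces an isomorphism on $\check H^*$. We also use that $\check H^j(K)=0$ for
$j\ge d$ when $K$ is a proper compact subset of $\Sp$.

\item[(T5)] \citep{VY10}. Let $d\ge2$. Suppose that a subset of $\R{\rm P}^d$
contains $d+2$ points in general position, and that it contains the common point
of any $d$ independent hyperplanes that it spans. Then it contains all points
that are rational in that frame, so it is dense. Also, every collineation of
$\R{\rm P}^d$ is induced by a linear map.
\end{enumerate}

We write $\Ent$ for Shannon entropy. The following inequality is a form of
Shearer's lemma; see \citet{MT10}. Let $(\zeta_t)_{t\in T}$ and $W$ be discrete
random variables, and let $T_1,T_2,\ldots$ be subsets of the finite set $T$ that
cover each element at most $l$ times. Then
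\begin{equation}\label{eq:shearer}
\sum_j\Ent(\zeta_{T_j}\mid\zeta_{T\setminus T_j},W)\le l\,\Ent(\zeta_T\mid W).
\end{equation}
To see this, order $T$ and bound the $j$th term by
$\sum_{t\in T_j}\Ent(\zeta_t\mid\zeta_{<t},W)$.

\subsection{Proof of Lemma \ref{lem:balls}}\label{app:balls}

Here $X_0,X_1,\ldots$ are iid from $\lambda$, and $u\sim\nu$ is a normal to
$X_1,\ldots,X_d$ with a fair sign.

(a) Fix $i\le d$, the points $X_j$ with $j\ne i$, and a ball $N$ from a
countable base of $\Sp$. Project onto the plane orthogonal to those $d-1$
points, and let $\alpha(x)$ be the polar angle of the image of $x$. The image of
$\lambda|_N$ under $\alpha$ has no atoms. So for almost every $x\in N$, every
one-sided neighbourhood of $\alpha(x)$ has positive mass under this image. It
follows that, almost surely, every neighbourhood of every $X_i$ has positive
$\lambda$-mass on both sides of $u^\perp$. If $v\ne\pm u$, then
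$v\cdot X_i\ne0$ for some $i\le d$. Then $v\cdot x$ has constant sign near
$X_i$, and so $\rho(u,v)>0$.

(b) Choose $w_0$ with $w_0\cdot x>0$ and $\rho(w,w_0)<r/2$. Suppose that
$w_{i-1}$ is orthogonal to $X_1,\ldots,X_{i-1}$ and that $w_{i-1}\cdot x>0$,
where $i\le d$. Take a great circle through $w_{i-1}$ that is orthogonal to
$X_1,\ldots,X_{i-1}$. It meets the open hemisphere $\{v:v\cdot x>0\}$ in a half
circle of $\rho$-length one. This half circle contains an arc through $w_{i-1}$
of $\rho$-length $r/(2d)$. With conditional probability $r/(2d)$, the great
sphere $X_i^\perp$ crosses that arc, and we let $w_i$ be the crossing point. If
all $d$ steps succeed, then $w_d=\pm u$, $w_d\cdot x>0$ and $\rho(w,w_d)<r$. So
the measure in (b) is at least $\frac12(r/2d)^d$.

(c) Let $n=d+\lceil1/r\rceil$. Condition on $X_0,\ldots,X_d$ and $u$, and
suppose that $X_0^\perp$ contains a point $w\in B(u,r)$. With probability at
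least $(1-r)^{n-d}\ge1/8$, none of $X_{d+1}^\perp,\ldots,X_n^\perp$ separates
$u$ from $w$. In that case $u$ is a vertex of a closed cell of the arrangement
$X_1^\perp,\ldots,X_n^\perp$ that meets $X_0^\perp$. By exchangeability and
(T2), this last event has probability at most $Cn^{d-1}/\binom nd\le Cr$. \qed

\subsection{Proof of Theorem \ref{thm:rigid}}\label{app:rigid}

Let $q:\Sp\to\Sigma$ be the quotient map that collapses each fiber of $\rho$.
Then $(\Sigma,\rho)$ is a compact geodesic metric space. We also write $\nu$ for
its image on $\Sigma$. For $x\in\Sp$, put
$$
H_x=q\bigl(\{u:u\cdot x\ge0\}\bigr).
$$
The map $x\mapsto H_x$ is continuous for the Hausdorff metric on compact subsets
of $\Sigma$. Let $G$ be the group of isometries of $\Sigma$ that preserve the
law of $H_X$ for $X\sim\lambda$. It is a closed subgroup of the isometry group,
so it is compact. Let $O$ be the orbit of $q(e)$.

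\medskip\noindent\textbf{Step 1: $q(U)\subseteq O$.}
Let $u\in U$. Let $X_i$ be iid from $\mu$, and let $X_i'$ be iid from $\lambda$
conditioned on $u\cdot x>0$. The order types of the two infinite sequences have
the same law, so we may couple the sequences to have the same order type. Lunes
form a VC class. So, almost surely and uniformly in $v$ and $w$, the fraction of
$i\le n$ with $(v\cdot X_i)(w\cdot X_i)<0$ converges to $\rho(v,w)$. The same
holds for the $X_i'$. Also, the empirical measures of the points $\pm X_i$ and
of the points $\pm X_i'$ both converge weakly to $\lambda$. Fix an outcome with
these properties, and put
$$
R_n=\bigl\{(q(v),q(v')):\ (v\cdot X_i)(v'\cdot X_i')>0\text{ for all }i\le n\bigr\}.
$$
The two arrangements have the same sign vectors, so both projections of $R_n$
are dense in $\Sigma$. The set $R_n$ contains $(q(e),q(u))$. Moreover
$|\rho(p_1,p_2)-\rho(p_1',p_2')|\to0$ uniformly over
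$(p_1,p_1'),(p_2,p_2')\in R_n$. Along a subsequence, the closures of the $R_n$
therefore converge to the graph of an isometry $g$ with $g\,q(e)=q(u)$.

Along this subsequence $\eta_n=\sup_{(p,p')\in R_n}\rho(gp,p')\to0$. The open
cells on one side of $X_i^\perp$ are dense in the corresponding closed
hemisphere, and likewise for $X_i'$. So for every $i\le n$, the Hausdorff
distance between $gH_{\pm X_i}$ and $H_{\pm X_i'}$ is at most $\eta_n$. Passing
to the limit in the empirical measures shows that $g\in G$. In particular
$\nu(O)>0$.

\medskip\noindent\textbf{Step 2: $G$ is transitive.}
Suppose that the compact set $O$ is not all of $\Sigma$. Follow a shortest path
from $O$ to a point outside it, and apply elements of $G$. We find that for
every small $r$ and every $p\in O$ there is a point $w(p)$ with
$$
\rho(p,w(p))=\rho(O,w(p))=r .
$$
Put $K_0=8C/\nu(O)$, with $C$ as in Lemma \ref{lem:balls}(c). By Markov's
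inequality, the set $O_r=\{p\in O:\psi(p,4r)\le K_0r\}$ has measure at least
$\nu(O)/2$. If a normal to $X_1,\ldots,X_d$ lies in a ball, then every
$X_i^\perp$ meets that ball. Hence $\nu(B(p,4r))\le(K_0r)^d$ for $p\in O_r$. So
a maximal $4r$-separated subset of $O_r$ has at least $\nu(O)/\{2(K_0r)^d\}$
points.

For these points the balls $B(w(p),r/2)$ are disjoint. Each has measure at least
$cr^d$ by Lemma \ref{lem:balls}(b). They lie in the shell
$\{p':r/2<\rho(O,p')<3r/2\}$. So this shell has measure bounded below by a
positive number that does not depend on $r$. This is impossible, since
infinitely many of the shells are disjoint.

\medskip\noindent\textbf{Step 3: every $H_x$ equals $H_y$ for some $y\in\supp\,\lambda$.}
The measure $\nu$ is symmetric. It also vanishes on great spheres, because a
fixed point almost surely lies outside the span of $X_1,\ldots,X_d$. Let
$\rho^*$ and $\nu^*$ be obtained from $\nu$ as $\rho$ and $\nu$ were obtained
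from $\lambda$. We claim that
\begin{equation}\label{eq:fibers}
H_x=H_y\iff\rho^*(x,y)=0 .
\end{equation}
If $u$ is sharp, then $q(u)\in H_x$ exactly when $u\cdot x\ge0$. With Lemma
\ref{lem:balls}(a), this gives the forward implication. By Lemma
\ref{lem:balls}(b), $H_x$ is the support of the image under $q$ of $\nu$
restricted to $\{u:u\cdot x>0\}$. This gives the converse.

So the map $x\mapsto H_x$ has contractible fibers. By (T4), every compact set of
sets $H_x$ has the same cohomology as its preimage in $\Sp$. In particular its
cohomology vanishes above degree $d$.

Let $\Omega=\{H_y:y\in\supp\,\lambda\}$. This is the support of the law of
$H_X$, so it is invariant under $G$. Consider the compact space
$$
\mathcal E=\{(u,H)\in\Sp\times\Omega:\ q(u)\in H\}.
$$
The fiber of $\mathcal E\to\Omega$ over $H_x$ is $q^{-1}(H_x)$. This set and the
closed hemisphere $\{u:u\cdot x\ge0\}$ both map onto $H_x$ with contractible
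fibers. By (T4) it is acyclic, and by (T4) again
$\check H^*(\mathcal E)\cong\check H^*(\Omega)$.

Now consider the other projection $\mathcal E\to\Sp$. The space $\Sigma$ is
geodesic, so it is connected and locally connected. By Lemma
\ref{lem:balls}(b) it can be covered by $Cr^{-d}$ balls of radius $r$, so it is
finite-dimensional. By Step 2 and (T3), $G$ is a Lie group. Hence every point of
$\Sigma$ has a neighbourhood with a continuous map $p\mapsto g_p\in G$ such that
$g_p\,q(e)=p$. The maps $(u,H)\mapsto(u,g_{q(u)}^{-1}H)$ show that
$\mathcal E\to\Sp$ is a locally trivial bundle with the nonempty compact fiber
$$
W=\{H\in\Omega:q(e)\in H\}.
$$

Let $t$ be the largest degree with $\check H^t(W)\ne0$, so that $0\le t\le d$.
The bundle is trivial over the two closed hemispheres of $\Sp$. The
Mayer--Vietoris sequence therefore contains
$$
\check H^{d-1+t}(W)\oplus\check H^{d-1+t}(W)\longrightarrow
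\check H^{d-1+t}(S^{d-1}\times W)\longrightarrow\check H^{d+t}(\mathcal E).
$$
The first group is zero because $d\ge2$. The second is nonzero by the K\"unneth
formula. Hence $\check H^{d+t}(\Omega)\ne0$. So the preimage of $\Omega$ in
$\Sp$ has nonzero cohomology in a degree at least $d$, and it must be all of
$\Sp$.

\medskip\noindent\textbf{Step 4: $\lambda$ has full support.}
By Step 3 and (\ref{eq:fibers}), every point that is sharp for $\rho^*$ lies in
$\supp\,\lambda$. Lemma \ref{lem:balls}(a), applied to $\nu$, then gives
$\supp\,\nu^*\subseteq\supp\,\lambda$. By continuity, a normal to $d$ linearly
independent points of $\supp\,\lambda$ lies in $\supp\,\nu$. In the same way, a
normal to $d$ linearly independent points of $\supp\,\nu$ lies in
$\supp\,\nu^*$, and hence in $\supp\,\lambda$. Also $\supp\,\lambda$ contains
$d+2$ points in general position. By (T5), this closed symmetric set is $\Sp$.

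\medskip\noindent\textbf{Step 5: conclusion.}
Now $\rho$ is a metric, $\Sigma=\Sp$, and $\Omega$ consists of all closed
hemispheres. Each $g\in G$ permutes the closed hemispheres. It commutes with the
antipodal map, since $-u$ is the only point at distance one from $u$. By (T5),
$g(u)=Au/|Au|$ for a matrix $A$ with $|\det A|=1$. These matrices form a bounded
group, because $G$ is equicontinuous. After a linear change of coordinates in
$u$, and the dual change in $x$, they are orthogonal. Then $gH_x=H_{gx}$, so
$\lambda$ is invariant under a transitive compact group of orthogonal maps. Thus
$\lambda$ is uniform in the new coordinates, and $\mu$ is a Cauchy law. \qed

\subsection{Proof of Lemma \ref{lem:increments}}\label{app:increments}

We may assume that $n$ is large.

(a) Let $x,x'\in\Sp_+$ be at angle $r\ge n^{-d}$. Split the sample into $d^2+1$
groups of size at least $l=\lfloor n/(d^2+1)\rfloor$. Among $l$ points of one
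group, let $N$ count the $d$-subsets whose span separates $x$ from $x'$. The
span of $d$ sample points is uniformly distributed, so $\E N=\binom ld r/\pi$.

Condition on $j\le d-1$ points of a $d$-subset, and let $\Pi$ be the projection
onto their orthogonal complement. The conditional probability of separation is
$$
w_j=\angle(\Pi x,\Pi x')/\pi\le C\min(1,r/|\Pi x|).
$$
The range of $\Pi$ is a uniform subspace of dimension at least two, so
$\Pp(|\Pi x|\le t)\le Ct^2$. Hence $\E w_j^2\le Cr^2\log n$. Since
${\sf Var}\,N\le\E N+C\sum_{j=1}^{d-1}n^{2d-j}\E w_j^2$, Chebyshev's inequality
gives
$$
\Pp(N=0)\le\frac{C}{n^dr}+\frac{C\log n}{n}.
$$
The groups are independent, so integrating over $x'$ gives
$$
\E V_n(x)\le Cn^{-d^2}+C\int_{n^{-d}}^\pi(n^dr)^{-d^2-1}r^{d-1}\,dr
+C\Bigl(\frac{\log n}{n}\Bigr)^{d^2+1}\le Cn^{-d^2}.
$$

(b) Let $X\sim\mu$ be independent of the sample. For $a\le b$, put
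$h(a,b)=\Ent(\sigma_a(X)\mid\chi_b)$, so that $h(b,b)=\E(Z_{b+1}-Z_b)$.
Conditioning on the points themselves, and using (a) with Jensen's inequality,
\begin{equation}\label{eq:hlower}
h(a,b)\ge-\E\log V_a(X)\ge d^2\log a-C_0
\end{equation}
for a constant $C_0$. With (T1), this bounds $h(b,b)-d^2\log b$ on average over
$b$. We use exchangeability to obtain a bound at $b=n$.

Let $a=\lfloor n/4\rfloor$ and $g_b=h(b,b)-d^2\log a+C_0$. Let $2a<b\le n$.
Apply (\ref{eq:shearer}) to the coordinates of $\sigma_b(X)$ that are not in
$\sigma_a(X)$, conditionally on $(\chi_b,\sigma_a(X))$. For $a<i\le b$, let
$T_i$ consist of the $d$-subsets that contain $i$. By exchangeability, every
term on the left of (\ref{eq:shearer}) equals $h(b,b)-h(b-1,b)$. So
$$
(b-a)\{h(b,b)-h(b-1,b)\}\le d\,\{h(b,b)-h(a,b)\}\le d\,g_b .
$$
Since $h(b-1,b-1)\ge h(b-1,b)$, we get $g_{b-1}\ge(1-d/a)g_b$. As $g_n\ge0$, it
follows that $g_b\ge cg_n$ for $2a\le b\le n$. On the other hand, (T1) gives
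$$
\sum_{b=1}^nh(b,b)=\Ent(\chi_{n+1})\le d^2n\log n+Cn .
$$
Using (\ref{eq:hlower}) for the terms with $b<2a$, we find
$\sum_{b=2a}^ng_b\le Cn$. Hence $g_n\le C$, which gives $\E\Delta_n\le C$.

For the lower tail, Jensen's inequality and (a) give
$$
\E e^{-\Delta_n}=n^{d^2}\,\E\sum_\tau\Pp(\sigma_n(X)=\tau\mid\chi_n)^2
\le n^{d^2}\,\E V_n(X)\le C .
$$
Finally, $|\Delta_n|\le\Delta_n+2e^{-\Delta_n}$.

(c) Apply (\ref{eq:shearer}) to the coordinates of $\chi_m$. For each $k$-subset
$I$ of the indices, let $T_I$ consist of the $k$-subsets that share at least two
elements with $I$. Each coordinate is covered at most $Cn^{k-2}$ times. By
exchangeability, each of the $\binom mk$ terms equals
$\Ent(\chi_m\mid\theta)=\E\Gamma_n$. So
$\E\Gamma_n\le Cn^{-2}\Ent(\chi_m)\le C\log n/n$. \qed

\subsection{Proofs of Lemmas \ref{lem:hidden} and \ref{lem:funk}}

\begin{proof}[Proof of Lemma \ref{lem:hidden}]
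Let $\kappa_j$ be the density of $j$ coordinates of $\xi_s$ with respect to
$\mu^j$. Then $\kappa_1=1$. Two bands whose normals make an angle $\alpha$
intersect in a set of measure at most $C\min(s,s^2/\sin\alpha)$. Indeed, if
$s\le(\sin\alpha)/10$, the intersection projects to a parallelogram of area
$4s^2/\sin\alpha$ near the origin of the plane of the normals. There the
projection of the uniform measure has bounded density. Otherwise the bound $Cs$
suffices. Hence
$$
\|\kappa_j\|_2^2\le C\int_0^{\pi/2}\min\Bigl(\frac1s,\frac1{\sin\alpha}\Bigr)^j
\sin^{d-1}\alpha\,d\alpha\le
\begin{cases}C\log(1/s),&j\le d,\\ C/s,&j=d+1.\end{cases}
$$
Under $\Pp$, two copies of $\kappa_j$ evaluated on index sets that share $l$
elements have inner product $\|\kappa_l\|_2^2$. This equals one for $l\le1$.

For (a), let $\bar\kappa$ be the average of $\kappa_k$ over all $k$-subsets of
the sample. Then $\Pp_s(A)=\E\bar\kappa\ind_A$, and
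$$
{\sf Var}\,\bar\kappa\le C\sum_{l=2}^kn^{-l}\|\kappa_l\|_2^2
\le\frac{C\log(n/\delta)}{n^2}+\frac{C}{\delta n}\to0 .
$$
For (b), let $\bar\kappa$ be the average of $\kappa_j$ over the $j$-subsets of
$\{1,\ldots,n+j\}$ that contain $i$. Again $\Pp_s(A)=\E\bar\kappa\ind_A$. For
large $n$,
$$
\E\bar\kappa^2\le1+C\sum_{l=2}^jn^{1-l}\|\kappa_l\|_2^2\le C/\delta ,
$$
and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:funk}]
Extend functions on $\Sp_+$ evenly to $\Sp$. Let $\mathcal R_sb(u)$ be the
average of $b$ over the band of $u$. By the Funk--Hecke formula
\citep{Groemer96}, $\mathcal R_s$ multiplies spherical harmonics of degree $l$
by a weighted average of $p_l$ over $[-s,s]$. Here $p_l$ is the Gegenbauer
polynomial with $p_l(1)=1$. Since $d\ge2$, we have
$\sup_{|t|\le1/2}|p_l(t)|\to0$ as $l\to\infty$. For each fixed $l$, the
multiplier tends to $p_l(0)$ as $s\to0$. So, in the operator norm on $L^2(\Sp)$,
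$$
\omega(s_0)=\sup_{s\le s_0}\|\mathcal R_s-\mathcal R_{s_0}\|\to0
\qquad\text{as }s_0\to0 .
$$
The integral of $\prod_jb(x_j)$ under $\xi_s$ is the average of
$(\mathcal R_sb)^k$ over $\Sp$. For each integer $l\ge1$, the power $F^l$ is a
mixture of such products with $0\le b\le M^l$. Therefore
$$
\Bigl|\int F^l\,d\xi_s-\int F^l\,d\xi_{s_0}\Bigr|\le kM^{kl}\omega(s_0).
$$
The admissible functions $\phi$ form a compact set in the uniform norm. So there
is a finite set of polynomials that approximates all of them to within
$\delta/3$. Choose $s_0$ so that the difference of the two integrals is at most
$\delta/3$ for each of these polynomials.
\end{proof}

\subsection{Proof of Theorem \ref{thm:anti}}\label{app:anti}

Fix $\delta\in(0,1/20)$. Put $s=\delta n^{-d}$ and $\Phi(z)=\Pp(Z_m\le z)$. We
will choose $M$, $\epsilon$ and $s_0$, in this order, depending only on $\delta$
and $d$. All statements are for large $n$.

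\medskip\noindent\textbf{Step 1: truncation.}
For $i\le m$, consider the cell of $X_i$ with respect to $n$ of the other $m-1$
points. Let $V_i^*$ be the largest measure of such a cell. Split the other
points into $d+1$ groups of nearly equal size. Deleting $d$ points leaves one
group intact, so Lemma \ref{lem:increments}(a) gives $\E V_i^*\le Cn^{-d^2}$.

Call an order type $\chi$ of size $m$ \emph{regular} if $P_m(\chi)>0$ and
$$
\Pp\bigl(V_i^*>Mn^{-d^2}\bigm|\chi_m=\chi\bigr)\le\frac{\delta}{2k}
\qquad\text{for }n<i\le m .
$$
By Markov's inequality, the $i$th condition fails for $\chi_m$ with
$\Pp$-probability at most $C/(M\delta)$. This failure event is invariant under
the permutations that fix $i$. By Lemma \ref{lem:hidden}(b), we can choose $M$
so that
\begin{equation}\label{eq:regular}
\Pp_s(\chi_m\text{ is not regular})\le\delta .
\end{equation}

For a configuration $y$ of $n$ points and a sign vector $\tau$, let $v_y(\tau)$
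be the measure of the set of points with sign vector $\tau$ relative to $y$. Let
$\pi_\chi$ be the law of $(X_1,\ldots,X_n)$ given $\chi_n=\chi$. For
$\theta=(\chi,\tau_1,\ldots,\tau_k)$, define
$$
F(\theta)=\int\prod_{j=1}^k\min\{n^{d^2}v_y(\tau_j),M\}\,\pi_\chi(dy),
\qquad
e^{-Y(\theta)}=P_n(\chi)\,n^{-kd^2}F(\theta).
$$
Without the truncation at $M$, the quantity $e^{-Y(\theta)}$ would be exactly
the $\Pp$-probability of $\theta$. So
\begin{equation}\label{eq:upper}
Z_m\le Y+\Gamma_n .
\end{equation}
On the other hand, $e^{-Y(\theta)}$ is at least the probability that $\theta$
occurs and that $V_i^*\le Mn^{-d^2}$ for all $i>n$. Since
$1-\delta/2\ge e^{-\delta}$, this gives
\begin{equation}\label{eq:lower}
\sum_{\chi'\text{ regular, }\chi'\text{ extends }\theta}P_m(\chi')
\le e^{\delta-Y(\theta)} .
\end{equation}
In particular, if $\chi_m$ is regular, then
$$
F\ge e^{-\delta}n^{kd^2}e^{Z_n-Z_m}\ge c\exp(-\Delta_n-\cdots-\Delta_{m-1}).
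$$
The variable $\Delta_{n+j-1}$ depends only on $X_1,\ldots,X_{n+j}$ and is
symmetric in the first $n+j-1$ of them. So Lemma \ref{lem:increments}(b), Lemma
\ref{lem:hidden}(b) and (\ref{eq:regular}) give an $\epsilon>0$ with
\begin{equation}\label{eq:tight}
\Pp_s(F<\epsilon)\le2\delta .
\end{equation}

\medskip\noindent\textbf{Step 2: widening the band.}
Condition on $X_1,\ldots,X_n$. As a function of the $k$ new points, $F$ has the
form required in Lemma \ref{lem:funk}, with
$b_y(x)=\min\{n^{d^2}v_y(\sigma_n(x)),M\}$. For $t\in\R$, the event
$\{Y\le t\}$ equals $\{F\ge\Lambda\}$, where
$\Lambda=n^{kd^2}e^{-t}/P_n(\chi_n)$ is fixed by the conditioning. Put
$\Lambda'=\max(\Lambda,\epsilon)$. There is a function $\phi$ with
$$
\ind(F\ge\Lambda')\le\phi(F)\le\ind(F\ge e^{-\delta}\Lambda')
$$
and Lipschitz constant at most $L=1/\{\epsilon(1-e^{-\delta})\}$. Take $s_0$
from Lemma \ref{lem:funk}. Together with (\ref{eq:tight}), that lemma gives
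$$
\Pp_s(Y\le t)\le\Pp_{s_0}(Y\le t+\delta)+3\delta .
$$
The density of $\Pp_{s_0}$ with respect to $\Pp$ is at most $\beta_{s_0}^{-k}$.
So $\Pp_{s_0}(\Gamma_n>\delta)\to0$ by Lemma \ref{lem:increments}(c). The event
$\{Z_m\le z\}$ is invariant under all permutations. By (\ref{eq:upper}) and
Lemma \ref{lem:hidden}(a),
\begin{equation}\label{eq:transfer}
\Pp_s(Y\le t)\le\Phi(t+2\delta)+4\delta\qquad\text{for all }t .
\end{equation}

\medskip\noindent\textbf{Step 3: reflection.}
Under $\Pp_s$, let $u$ be the normal of the band. Reflect each of
$X_{n+1},\ldots,X_m$ in $u^\perp$, and replace the image by its antipode if it
leaves $\Sp_+$. The resulting configuration again has law $\Pp_s$. Write
$\chi_m'$, $\theta'$ and $Z_m'$ for the quantities computed from it.

The reflection moves each point by an angle of at most $\pi s$. The image leaves
$\Sp_+$ with probability at most $Cs$. It is separated from the original point
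by a hyperplane spanned by $X_1,\ldots,X_n$ with probability at most
$\binom nds\le\delta$. A reflection reverses the sign of
$\det(X_{n+1},\ldots,X_m)$. So with probability at least $1-C\delta$, we have
$\theta'=\theta$ and $\chi_m'\ne\chi_m$, and both order types are regular. On
this event (\ref{eq:lower}) gives $e^{-Z_m}+e^{-Z_m'}\le e^{\delta-Y}$. Hence,
for every $z$,
$$
\ind(Z_m\le z)+\ind(Z_m'\le z)\le\ind(Y\le z+\delta)+\ind(Y\le z+\delta-\log2).
$$
Take expectations, and apply Lemma \ref{lem:hidden}(a) on the left and
(\ref{eq:transfer}) on the right. We obtain
$$
2\Phi(z)\le\Phi(z+3\delta)+\Phi(z+3\delta-\log2)+C\delta\qquad\text{for all }z .
$$

\medskip\noindent\textbf{Step 4: conclusion.}
Since $\log2-3\delta\ge1/2$, the last inequality implies
$$
\Phi(z)-\Phi(z-1/2)\le\Phi(z+3\delta)-\Phi(z)+C\delta .
$$
Given $w\in\R$, apply this with $z=w+3\delta l$ for the integers
$0\le l\le1/(12\delta)$. Each left side is at least $\Phi(w)-\Phi(w-1/4)$. The
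increments on the right sum to at most one. Averaging over $l$ gives
$$
\sup_w\{\Phi(w)-\Phi(w-1/4)\}\le C\delta
$$
for large $n$. The constant $C$ does not depend on $\delta$, and $\delta$ is
arbitrary. \qed

\begin{thebibliography}{99}

\bibitem[Alon(1986)]{Alon86}
Alon, N. (1986). The number of polytopes, configurations and real matroids.
\emph{Mathematika}, 33, 62--71.

\bibitem[Cardinal et al.(2020)]{CFH20}
Cardinal, J., Fabila-Monroy, R., \& Hidalgo-Toscano, C. (2020). Chirotopes of
random points in space are realizable on a small integer grid. arXiv:2001.08062.

\bibitem[Clarkson and Shor(1989)]{CS89}
Clarkson, K. L., \& Shor, P. W. (1989). Applications of random sampling in
computational geometry, II. \emph{Discrete Comput. Geom.}, 4, 387--421.

\bibitem[Devillers et al.(2018)]{DDGG18}
Devillers, O., Duchon, P., Glisse, M., \& Goaoc, X. (2018). On order types of
random point sets. arXiv:1812.08525.

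\bibitem[Edelsbrunner et al.(1993)]{ESS93}
Edelsbrunner, H., Seidel, R., \& Sharir, M. (1993). On the zone theorem for
hyperplane arrangements. \emph{SIAM J. Comput.}, 22, 418--429.

\bibitem[Goaoc et al.(2018)]{GHJSV18}
Goaoc, X., Hubard, A., de Joannis de Verclos, R., Sereni, J.-S., \& Volec, J.
(2018). Limits of order types. arXiv:1811.02236.

\bibitem[Goaoc and Welzl(2023)]{GW23}
Goaoc, X., \& Welzl, E. (2023). Convex hulls of random order types.
\emph{J. ACM}, 70(1). arXiv:2003.08456.

\bibitem[Goodman and Pollack(1986)]{GP86}
Goodman, J. E., \& Pollack, R. (1986). Upper bounds for configurations and
polytopes in $\R^d$. \emph{Discrete Comput. Geom.}, 1, 219--227.

\bibitem[Groemer(1996)]{Groemer96}
Groemer, H. (1996). \emph{Geometric Applications of Fourier Series and Spherical
Harmonics}. Cambridge University Press.

\bibitem[Madiman and Tetali(2010)]{MT10}
Madiman, M., \& Tetali, P. (2010). Information inequalities for joint
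distributions, with interpretations and applications.
\emph{IEEE Trans. Inform. Theory}, 56, 2699--2713.

\bibitem[Montgomery and Zippin(1955)]{MZ55}
Montgomery, D., \& Zippin, L. (1955). \emph{Topological Transformation Groups}.
Interscience.

\bibitem[Spanier(1966)]{Spanier66}
Spanier, E. H. (1966). \emph{Algebraic Topology}. McGraw-Hill.

\bibitem[Veblen and Young(1910--1918)]{VY10}
Veblen, O., \& Young, J. W. (1910--1918). \emph{Projective Geometry}, Volumes I
and II. Ginn.

\bibitem[Welzl(1992)]{Welzl92}
Welzl, E. (1992). On spanning trees with low crossing numbers. In \emph{Data
Structures and Efficient Algorithms}, LNCS 594, 233--249. Springer.

\end{thebibliography}

\end{document}
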